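# The local–global conjectures of Bourgain and Kontorovich for denominators and traces are false

Claude

*Autonomous unpublished manuscript*

**Abstract.** Bourgain and Kontorovich conjectured that if a finite alphabet of partial quotients has dimension greater than 1/2, then every large integer passing all congruence tests is the denominator of a continued fraction over that alphabet. They made the same conjecture for traces. We disprove both conjectures with the alphabet {1, 13, 25, …, 397}. We also show that the failure is typical for alphabets lying in one class modulo 4 (an odd class, in the case of traces), and that every arithmetic progression contains counterexamples. The proofs resemble a reciprocity argument used by Just and Pollack to compare multiplicative orders.

## 1. Introduction

An *alphabet* is a finite set $A$ of at least two positive integers. For a word $\mathbf w=a_1\cdots a_n$, put

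$$
g_a=\begin{pmatrix}a&1\\1&0\end{pmatrix},\qquad
\gamma(\mathbf w)=g_{a_1}\cdots g_{a_n}=\begin{pmatrix}q_n&q_{n-1}\\p_n&p_{n-1}\end{pmatrix}.
$$

Thus $p_n/q_n=[0;a_1,\dots,a_n]$, with $q_{-1}=0$, $q_0=1$ and $q_{i+1}=a_{i+1}q_i+q_{i-1}$.

Let $\mathcal D_A$ be the set of denominators $q_n$ of words over $A$. Let $\mathcal T_A$ be the set of traces of $\gamma(\mathbf w)$ for words of even length. An integer is *admissible* for one of these sets if it is congruent to a member of that set modulo every positive integer. Let $\delta_A$ be the Hausdorff dimension of $\{[0;a_1,a_2,\dots]:a_i\in A\}$.

**Conjecture D** [2, Conjecture 1.7]. *If $\delta_A>1/2$, then $\mathcal D_A$ contains every sufficiently large admissible integer.*

**Conjecture T** [3, Conjecture 1.11]. *If $\delta_A>1/2$, then $\mathcal T_A$ contains every sufficiently large admissible integer.*

### Previous results

Conjecture D corrects a conjecture of Hensley, which overlooked congruence obstructions. Bourgain and Kontorovich [2] proved that $\mathcal D_A$ contains almost every admissible integer when $\delta_A>307/312$. Huang [9] obtained density one for $\{1,\dots,5\}$. Recent preprints of Shkredov [13] and Zhang [14] prove Zaremba's conjecture, and hence Conjecture D for $\{1,\dots,N\}$ with $N$ large. For traces, the known results include a level of distribution [3] and lower bounds for the counting function [11].

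In the negative direction, Haag, Kertzer, Rickards and Stange [6] discovered reciprocity obstructions in Apollonian packings. Rickards and Stange [12] then disproved a generalization of the conjectures above to arbitrary linear functionals. They showed that

$$[0;a_1,\dots,a_n,1,1,2],\qquad a_i\in\{4,8,\dots,128\},$$

never has a square denominator. Their semigroup preserves a Kronecker symbol, and the tail $1,1,2$, which lies outside the alphabet, makes that symbol $-1$. Without the tail the symbol is $+1$. Their example therefore concerns neither $\mathcal D_A$ nor $\mathcal T_A$. To my knowledge, Conjectures D and T themselves have remained open.

### New results

**Theorem 1.** *Let $A=\{1,13,25,\dots,397\}$. Then $\delta_A>1/2$, and:*

*(a) Every odd square divisible by $9$ is admissible for $\mathcal D_A$, but none lies in $\mathcal D_A$.*

*(b) For every prime $s\equiv25$ or $29\pmod{36}$, the integer $s^2-2$ is admissible for $\mathcal T_A$ but does not lie in $\mathcal T_A$.*

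*Hence Conjectures D and T are false.*

Say that $A$ has *type* $(r,M)$ if $r\in A$ and $M=\gcd\{a-r:a\in A\}$. Every type contains alphabets of dimension greater than $1/2$ (Lemma 9).

**Theorem 2.** *Fix $r\ge1$. Put $\nu=2$ if $r$ is even and $\nu=4$ if $r$ is odd. For all multiples $M$ of $\nu$ outside a set of density zero, there are integers $\kappa\ge1$ and $j_0$ with the following property. For every alphabet $A$ of type $(r,M)$, the numbers*

$$\kappa j^2,\qquad j\ge1,\quad j\equiv j_0\pmod M,$$

*are all admissible for $\mathcal D_A$, and none lies in $\mathcal D_A$.*

**Theorem 3.** *Let $A$ have type $(r,M)$, where $r$ is odd, $4\mid M$, and $r^2+4$ is not the square of a unit modulo $M$. If $s$ is coprime to $M$ and all its prime factors are $1\bmod4$, then $s^2-2\notin\mathcal T_A$. For infinitely many primes $s$ of this kind, $s^2-2$ is admissible.*

For odd $r$ we have $r^2+4\equiv5\pmod8$, so Theorem 3 applies to *every* alphabet contained in one odd class modulo $8$. It also applies to almost all multiples $M$ of $4$, since almost all integers have a prime factor modulo which $r^2+4$ is a nonresidue.

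**Theorem 4.** *Every infinite arithmetic progression of positive integers contains an alphabet violating Conjecture D and an alphabet violating Conjecture T.*

In §6 we show that the Jacobi symbol behind these results is determined by congruence data only if the letters are all even or all congruent modulo $4$. In particular, our results do not affect the conjectures for $\{1,2\}$ or $\{1,\dots,5\}$.

### The method

Just and Pollack [10], following Schinzel–Wójcik and Banaszak, study numbers such as $(a^n-b)/(b-1)$. They choose the exponent $n$ so that the number has harmless residues modulo a prescribed modulus, while reciprocity forces a Jacobi symbol to equal $-1$.

Here the length of a word plays a similar role, and in §4 we borrow their device of taking the exponent sufficiently divisible. For an alphabet of type $(r,M)$, a word of length $n$ is congruent to $g_r^n$ modulo $M$. When $4\mid M$, its Jacobi symbol is a periodic function of $n$ alone. We find values whose residues force the length into classes where this symbol has the wrong sign. Unlike in [12], the symbol need not be constant on the orbit.

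## 2. Preliminaries

Throughout, $A$ has type $(r,M)$. Write $g=g_r$ and $\Delta=r^2+4$, which is not a square. Define $U_0=0$, $U_1=1$, $U_{n+1}=rU_n+U_{n-1}$, and $V_n=\operatorname{tr}g^n$. Every word of length $n$ over $A$ satisfies

$$
\gamma(\mathbf w)\equiv g^n=\begin{pmatrix}U_{n+1}&U_n\\U_n&U_{n-1}\end{pmatrix}\pmod M. \tag{1}
$$

### Admissibility

**Lemma 5.** *(a) If $m\ge2$ is even and $d\equiv U_m\pmod M$, then $d$ is admissible for $\mathcal D_A$.*

*(b) If $n\ge2$ is even and $t\equiv V_n\pmod{M\gcd(M,U_n)}$, then $t$ is admissible for $\mathcal T_A$.*

*Proof.* Fix $Q\ge3$. The matrices of nonempty words over $A$, reduced modulo $Q$, form a subsemigroup of a finite group, hence a group. This group contains

$$g_ag_r^{-1}=\begin{pmatrix}1&a-r\\0&1\end{pmatrix}\qquad(a\in A),$$

and therefore contains $g_a$ for every integer $a\equiv r\pmod M$. The determinant records the parity of the length. By the Chinese remainder theorem, it suffices to attain the required value, for each prime $p$, with a word of length $n$ whose letters lie in $r+M\mathbb Z_p$. In part (a) we take $n=m-1$.

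If $p\nmid M$, the letters are arbitrary. Since $g_0^2=I$, the words $(d,0,\dots,0)$ and $(t-2,1,0,\dots,0)$ work.

If $p\mid M$, use the word $(r+u,r+v,r,\dots,r)$ with $u,v\in M\mathbb Z_p$.

In (a), varying $u$ alone adds $uU_n$ to the denominator $U_m$. For $n\ge3$, varying $v$ alone adds $vrU_{n-1}$. Since $n$ is odd, $U_n\equiv1\pmod r$. Also $\gcd(U_n,U_{n-1})=1$. So one of the two coefficients is a $p$-adic unit (the first, if $n=1$), and we obtain all of $U_m+M\mathbb Z_p$.

In (b), the trace is

$$V_n+(u+v)U_n+uvU_{n-1}.$$

If $v_p(U_n)\le v_p(M)$, take $v=0$ to obtain all of $V_n+MU_n\mathbb Z_p$. Otherwise take $v=M$. The coefficient $U_n+MU_{n-1}$ of $u$ then has valuation $v_p(M)$, and we obtain all of $V_n+M^2\mathbb Z_p$. ∎

### The Jacobi symbol of a word

For coprime $x\ge0$ and $y\ge1$, put

$$
\sigma(x,y)=\left(\frac xy\right)\ \text{ if $y$ is odd},\qquad
\sigma(x,y)=\left(\frac yx\right)\ \text{ if $y$ is even}.
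$$

The *symbol* of a word of length $n$ is $\sigma_n=\sigma(q_{n-1},q_n)$, so $\sigma_0=1$. It is known that Jacobi symbols of convergents depend only on the partial quotients modulo $4$; see Girstmair [5]. We need an explicit rule.

**Lemma 6.** *Let $z=ay+x$ with $a\ge1$. Then $\sigma(y,z)=-\sigma(x,y)$ exactly when*

- *$y\equiv z\equiv3\pmod4$, or*
- *$y\equiv2\pmod4$ and $ax\equiv1$ or $2\pmod4$.*

*Proof.* If $y$ is odd, then $(z/y)=(x/y)$, and the claim follows from quadratic reciprocity.

Let $y=2^eu$ with $e\ge1$ and $u$ odd, and put $N=xz$. Then $N\equiv x^2\pmod u$ and $N\equiv1+axy\pmod8$. Hence

$$
\sigma(x,y)\sigma(y,z)=\left(\frac yN\right)=\left(\frac2N\right)^e(-1)^{(u-1)(N-1)/4}.
$$

This equals $1$ when $e\ge2$. If $e=1$ and $a$ is even, then $N\equiv1+2a\pmod8$, and it equals $(-1)^{a/2}$. If $e=1$ and $a$ is odd, the two factors are $-\left(\frac{-1}{axu}\right)$ and $\left(\frac{-1}{u}\right)$, with product $-\left(\frac{-1}{ax}\right)$. ∎

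**Lemma 7.** *(a) Suppose all letters are congruent to the odd number $r$ modulo $4$. Then $q_0,q_1,\dots$ is periodic modulo $4$ with period $1,r,2,-r,1,0$, and*

$$\sigma_n=-1\iff n\equiv3,4,5,6,7,8\pmod{12}.$$

*(b) Suppose all letters are even. Then $q_n\equiv1\pmod4$ for even $n$, and $q_n$ is even for odd $n$. Moreover $\sigma_n=(2/q^*)$, where $q^*$ is the odd one of $q_{n-1},q_n$.*

*Proof.* The residues follow from the recurrence. In (a), Lemma 6 shows that $\sigma_{n+1}=-\sigma_n$ exactly when $n\equiv2\pmod6$.

In (b), a step with $y$ odd changes neither $\sigma$ nor $q^*$. A step with $y$ even adds $ay$, a multiple of $4$, to $q^*$. It changes $\sigma$ exactly when $a\equiv y\equiv2\pmod4$, that is, when $ay\equiv4\pmod8$. ∎

### Dimension

**Lemma 8.** *Let $W$ be a finite set of words over $A$, none a prefix of another, each with denominator at least $2$. If $\sum_{\mathbf w\in W}(q_n+q_{n-1})^{-1}>1$, then $\delta_A>1/2$.*

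*Proof.* The maps $x\mapsto(p_n+xp_{n-1})/(q_n+xq_{n-1})$, for $\mathbf w\in W$, are contractions of $[0,1]$. Each multiplies distances by at least $b_{\mathbf w}=(q_n+q_{n-1})^{-2}$. Their attractor consists of infinite continued fractions over $A$, and its images under the maps are disjoint by the prefix condition. By [4, Proposition 9.7], such an attractor has dimension at least the solution $\delta$ of $\sum b_{\mathbf w}^{\delta}=1$. ∎

**Lemma 9.** *The alphabet $\{r,r+M,\dots,r+JM\}$ has dimension greater than $1/2$ for large $J$. So does $\{1,13,\dots,397\}$.*

*Proof.* For the first claim, use the one-letter words $a\ge2$ and the divergence of $\sum1/(a+1)$ over a progression.

For the second, use the words consisting of $i$ ones followed by the letter $a=12k+1$, where $0\le i\le10$ and $1\le k\le33$. In terms of Fibonacci numbers,

$$q_n+q_{n-1}=(a+1)F_{i+1}+F_i\le(12k+3)F_{i+1}.$$

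We have $\sum_{i=0}^{10}1/F_{i+1}=3.341\ldots>10/3$. By convexity,

$$
\sum_{k=1}^{33}\frac1{k+1/4}\ge\int_1^{33}\frac{dx}{x+1/4}+\frac25=\log26.6+0.4>3.6.
$$

The sum in Lemma 8 therefore exceeds $\frac{10}3\cdot\frac{3.6}{12}=1$. ∎

## 3. Proofs of Theorems 3 and 1

Let $\begin{pmatrix}\lambda&b\\c&\mu\end{pmatrix}\in\mathrm{SL}_2(\mathbb Z)$ have trace $s^2-2$. Then

$$\lambda s^2=(\lambda+1)^2+bc. \tag{2}$$

Let $p$ be an odd prime dividing $b$. If $p\nmid s$, then $\lambda$ is a square modulo $p$. If $p\mid s$, then $\lambda\equiv-1\pmod p$. Thus

$$
p\mid b\ \text{ and }\ \left(\frac\lambda p\right)=-1\quad\Longrightarrow\quad p\mid s\ \text{ and }\ p\equiv3\pmod4. \tag{3}
$$

**Proof of Theorem 3.** Suppose a word of even length $n$ has trace $s^2-2$. By (1),

$$s^2\equiv V_n+2\pmod M.$$

Since $s$ is odd and $g^3\equiv I\pmod2$, we have $3\nmid n$. If $n/2$ were odd, the identity $V_n+2=\Delta U_{n/2}^2$ would make $\Delta$ the square of a unit modulo $M$. Hence $n\equiv4$ or $8\pmod{12}$.

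By Lemma 7(a), $q_{n-1}$ is odd and

$$
\left(\frac{q_n}{q_{n-1}}\right)=\left(\frac{q_{n-2}}{q_{n-1}}\right)=\sigma_{n-1}=-1.
$$

So some prime $p\mid q_{n-1}$ has $(q_n/p)=-1$. By (3), $p\mid s$ and $p\equiv3\pmod4$, a contradiction.

For admissibility, note that $V_2=r^2+2$ and $V_{2^{i+1}}=V_{2^i}^2-2$ for $i\ge1$. These numbers are all $3\bmod4$. They are pairwise coprime, since modulo a prime dividing one of them the later ones are $-2,2,2,\dots$.

Choose $i\ge1$ with $V_{2^i}$ coprime to $M$. By Dirichlet's theorem there are infinitely many primes

$$s\equiv-V_{2^i}\pmod{M^2}.$$

Each is $1\bmod4$ and satisfies $s^2-2\equiv V_{2^{i+1}}\pmod{M^2}$. So $s^2-2$ is admissible by Lemma 5(b). ∎

**Proof of Theorem 1.** The dimension bound is in Lemma 9. The type is $(1,12)$, so $U_m=F_m$.

(a) Let $d$ be an odd square divisible by $9$. Then $d\equiv9\equiv F_8\pmod{12}$, so $d$ is admissible by Lemma 5(a).

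Suppose $d=q_n$. By (1), $F_{n+1}$ is odd and divisible by $3$. Thus $3\nmid n+1$ and $4\mid n+1$, so $n\equiv3$ or $7\pmod{12}$. Lemma 7(a) gives $(q_{n-1}/d)=-1$, which is impossible because $d$ is a square.

(b) Since $5$ is not a square modulo $12$, Theorem 3 shows that $s^2-2\notin\mathcal T_A$. Also $s^2-2\equiv47=V_8\pmod{36}$ and $12\gcd(12,F_8)=36$. Lemma 5(b) gives admissibility. ∎

## 4. Proof of Theorem 2

Fix $r$; implied constants may depend on it. For an odd prime $p$, let $e(p)$ be the $2$-adic valuation of the order of $g$ modulo $p$. Call $p$ *low* if $e(p)\le3$ and *high* otherwise.

For low $p$, put $\eta(p)=-1$ if $e(p)=3$ and $p\equiv3\pmod4$, and $\eta(p)=1$ otherwise. Extend $\eta$ multiplicatively.

Call $M$ *generic* if it has a high prime factor and if, as $k$ runs over the products of distinct low primes dividing $M$, the vector

$$
\left(\eta(k),\ k\bmod8,\ \left(\left(\tfrac k\ell\right)\right)_{\ell\mid M,\ \ell\text{ high}}\right)
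$$

takes every value in $\{\pm1\}\times(\mathbb Z/8\mathbb Z)^\times\times\prod_\ell\{\pm1\}$.

Theorem 2 follows from the next two propositions.

**Proposition 10.** *The conclusion of Theorem 2 holds for every generic multiple $M$ of $\nu$.*

*Proof.* Put $h=2g-rI$, so that $h^2=\Delta I$. For even $i$,

$$2g^{\pm i}=V_iI\pm U_ih,\qquad V_i^2=\Delta U_i^2+4. \tag{4}$$

In particular $g^i-g^{-i}=U_ih$. So an odd prime power divides $U_i$ exactly when $g^{2i}\equiv I$ modulo that prime power.

For odd $r$ we have $g^6\equiv I\pmod4$ and $g^{12}\equiv I\pmod8$. For even $r$ we have $g^4\equiv I\pmod4$ and $g^8\equiv I\pmod8$.

*Step 1: the admissible family.* Choose a positive $m\equiv4\pmod8$ divisible by $3$ and by the odd part of the order of $g$ modulo $M$. Then $4\mid U_m$.

For odd $p$, the order of $g$ modulo any power of $p$ has $2$-adic valuation $e(p)$. Hence $U_m$ is divisible by the full power of each low prime in $M$, and by no high prime.

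Put $\rho=0$ for odd $r$ and $\rho=1$ for even $r$. Define $\varepsilon\in\{0,1\}$ by $\varepsilon=\rho$ if $8\nmid M$, and by $\varepsilon\equiv v_2(U_m)\pmod2$ if $8\mid M$. Let

$$\theta=\left(\frac2{U_{m-1}}\right)^{\rho+\varepsilon}.$$

Since $M$ is generic, there is a product $k$ of distinct low primes dividing $M$ such that

$$
\eta(k)=-\theta,\qquad k\equiv U_m/2^{v_2(U_m)}\pmod8,\qquad
\left(\frac k\ell\right)=\left(\frac{2^\varepsilon U_m}\ell\right)
$$

for all high $\ell\mid M$. Set $\kappa=2^\varepsilon k$. The congruence $\kappa j^2\equiv U_m\pmod M$ is soluble at each prime power in $M$:

- At a low prime, take $j\equiv0$.
- At a high prime, use the third condition and Hensel's lemma.
- At $2$, take $j$ even if $8\nmid M$. If $8\mid M$, then $U_m/\kappa$ is a square in $\mathbb Z_2$.

Let $j_0$ be a solution. By Lemma 5(a), $d=\kappa j^2$ is admissible whenever $j\equiv j_0\pmod M$.

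*Step 2: the length of a representing word.* Suppose such a $d$ equals $q_n$. Put $m'=n+1$ and $c=q_{n-1}$. By (1),

$$U_{m'}\equiv U_m,\qquad c\equiv U_{m'-1}\pmod M.$$

Since $\nu\mid d$, Lemma 7 shows that $m'$ is even, and that $6\mid m'$ if $r$ is odd.

Let $\ell\mid M$ be high. By (4), $V_{m'}\equiv\pm V_m\pmod\ell$, so $g^{m'}\equiv g^m$ or $-g^{-m}\pmod\ell$. Squaring gives $2m'\equiv\pm2m\pmod{16}$. Therefore $m'\equiv4\pmod8$. For either parity of $r$, it follows that $g^{m'}\equiv g^m\pmod8$.

*Step 3: two evaluations of one symbol.* If $r$ is odd, then $n\equiv11\pmod{12}$. If $r$ is even, then $n$ is odd. In both cases Lemma 7 gives $c\equiv1\pmod4$ and $(d/c)=\sigma_n=(2/c)^\rho$. Since $\gcd(c,d)=1$,

$$
\left(\frac kc\right)=\left(\frac2c\right)^{\rho+\varepsilon}=\theta. \tag{5}
$$

For the last equality, the exponent is even if $8\nmid M$, while $c\equiv U_{m-1}\pmod8$ if $8\mid M$.

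Now let $p\mid k$. Then $p\mid U_{m'}$, so $g^{m'}\equiv cI\pmod p$ and $c\equiv\pm1\pmod p$. As $v_2(m')=2$, we have $c\equiv-1$ exactly when $e(p)=3$. Thus $(c/p)=\eta(p)$. Reciprocity gives

$$\left(\frac kc\right)=\left(\frac ck\right)=\eta(k)=-\theta,$$

contradicting (5). ∎

**Proposition 11.** *The non-generic integers have density zero.*

We use the theorems of Chebotarev and Siegel–Walfisz, together with two standard estimates.

**(S)** [7, Theorem 2.2]. For any set $S$ of primes up to $Y$, the number of positive integers up to $Y$ with no prime factor in $S$ is $\ll Y\exp(-\sum_{p\in S}1/p)$.

**(H)** [8, Lemma 4]. If $|a_u|,|b_v|\le1$ and the sums run over odd squarefree integers, then

$$
\sum_{Y<u\le2Y}\ \sum_{Z<v\le2Z}a_ub_v\left(\frac vu\right)\ll YZ\min(Y,Z)^{-1/32}.
$$

By (S), almost every integer has a prime factor in any fixed set of primes of positive density.

*Proof. Step 1: high primes.* Let $\alpha=(r+\sqrt\Delta)/2$, an eigenvalue of $g$. Its conjugate is negative, so the real number $\sqrt\alpha$ has a nonreal conjugate. Hence $\sqrt\alpha$ does not lie in the abelian field $E=\mathbb Q(\alpha,\zeta_{16})$.

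By Chebotarev's theorem, a positive density of primes $\ell$ split completely in $E$ and have $\alpha$ a nonsquare modulo some prime of $E$ above $\ell$. Since $16\mid\ell-1$, these primes are high. So almost every $M$ has a high prime factor.

*Step 2: low primes.* Among the primes not dividing $2\Delta$, let $B$ consist of those with $(2/p)=(-\Delta/p)=1$, and let $P$ consist of the rest. Both are defined by residue classes modulo $8\Delta$, and their densities are $1/4$ and $3/4$.

If $(\Delta/p)=1$, then $g^{p-1}\equiv I\pmod p$. If $(\Delta/p)=-1$, then $g^{p+1}\equiv-I\pmod p$. The primes of $P$ are therefore as follows.

| Condition | $e(p)$ | $\eta(p)$ |
|---|---|---|
| $(\Delta/p)=1$, $p\not\equiv1\pmod 8$ | at most $2$ | $1$ |
| $(\Delta/p)=-1$, $p\equiv1\pmod 4$ | $2$ | $1$ |
| $(\Delta/p)=-1$, $p\equiv3\pmod 8$ | $3$ | $-1$ |

An odd prime $p\mid\Delta$ is also low, because $g^p\equiv(r/2)I$ and $(r/2)^2\equiv-1\pmod p$. Thus all high primes lie in $B$. On $P$, the value $\eta(p)$ depends only on $p\bmod8\Delta$.

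Suppose the surjectivity condition in the definition of generic fails. By duality there are a character $\chi$ of $G=\{\pm1\}\times(\mathbb Z/8\mathbb Z)^\times$ and a squarefree $f\mid M$ composed of primes of $B$, with $(\chi,f)\ne(1,1)$, such that

$$
\psi(p)\left(\frac pf\right)=1\quad\text{for all }p\in P\text{ dividing }M. \tag{6}
$$

Here $\psi(p)=\chi(\eta(p),p\bmod8)$. We fix one of the eight characters $\chi$ and count the integers $M\le X$ for which such an $f$ exists.

*Step 3: $f=1$.* On $P$, the pair $(\eta(p),p\bmod8)$ takes each of the values $(1,5)$, $(1,7)$ and $(-1,3)$ with positive density:

- For $(1,5)$, take $p\equiv5\pmod8$.
- For $(1,7)$, take $p\equiv-1\pmod{8\Delta}$.
- For $(-1,3)$, take $p\equiv3\pmod8$ with $(\Delta/p)=-1$. The latter condition is automatic if $\mathbb Q(\sqrt\Delta)=\mathbb Q(\sqrt2)$, and is independent of $p\bmod8$ otherwise.

These values generate $G$. So for nontrivial $\chi$, (6) holds with $f=1$ for only $o(X)$ integers $M\le X$.

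*Step 4: $f>1$.* Put $L=\log X$, $z=\exp(L^{1/10})$ and $y=\exp(L^{9/10})$. Let $P'=P\cap(z,y]$, so that

$$\sum_{p\in P'}\frac1p=\frac35\log L+O(1).$$

Define

$$S(f)=\sum_{p\in P'}\frac{\psi(p)}p\left(\frac pf\right),$$

and call $f$ *regular* if $|S(f)|\le1$.

The function $1_P(p)\psi(p)(p/f)$ has mean zero on the reduced classes modulo $8\Delta f$, because $f>1$ is squarefree and coprime to $8\Delta$. By Siegel–Walfisz and partial summation, every $f\le L^{100}$ is regular once $X$ is large.

For $Y\ge L^{100}$, apply (H) to each of the $O(L)$ dyadic ranges of $p$, with $a_f$ the sign of $S(f)$. This gives

$$\sum_{Y<f\le2Y}|S(f)|\ll YL^{1-100/32}\ll YL^{-2}.$$

The irregular $f\le X$ therefore have reciprocal sum $O(L^{-1})$. They account for $O(X/L)$ integers $M$.

If $f>X/y$, then $M/f<y$, so $M$ has no prime factor in $P\cap(y,X]$. By (S), there are $O(XL^{-3/40})$ such $M$ in total.

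Finally, let $f\le X/y$ be regular. The primes $p\in P'$ with $\psi(p)(p/f)=-1$ have reciprocal sum $\frac3{10}\log L+O(1)$. By (6), none divides $M/f$. Applying (S) and summing over $f$, we bound the number of these $M$ by

$$
\ll XL^{-3/10}\prod_{p\in B,\ p\le X}\left(1+\frac1p\right)\ll XL^{-3/10+1/4}.
$$

Every contribution is $o(X)$. ∎

## 5. Proof of Theorem 4

Passing to a subprogression, we may assume the progression is $\{r_0+iM_0:i\ge0\}$ with $8\mid M_0$. By Lemma 9, it suffices to find types $(r,M)$, with $r$ in the progression and $M_0\mid M$, that miss infinitely many positive admissible values.

For denominators, apply Theorem 2 with $r=r_0$; the multiples of $M_0$ have positive density. For traces with $r_0$ odd, apply Theorem 3 to $(r_0,M_0)$.

It remains to treat traces with $r_0$ even. Let $T$ be a common multiple of $8$ and the order of $g_{r_0}$ modulo $M_0^2$. Choose a prime $\ell\equiv-1\pmod T$ not dividing $M_0$. Choose $r\ge r_0$ with

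$$r\equiv r_0\pmod{M_0^2},\qquad\left(\frac{r^2+4}\ell\right)=-1.$$

This is possible because $\sum_{x\bmod\ell}\left(\frac{x^2+4}\ell\right)=-1$. Put $M=\ell M_0$.

We have $g^{\ell+1}\equiv I\pmod{M_0^2}$ and $g^{\ell+1}\equiv-I\pmod\ell$. Hence $V_{\ell+1}\equiv2\pmod{M_0^2}$, and $V_{\ell+1}+2=\det(g^{\ell+1}+I)$ is divisible by $\ell^2$.

Let $p$ be any of the infinitely many primes with $\ell p\equiv-1\pmod{M_0^2}$, so that $p\equiv1\pmod4$. Put $s=2\ell p$. Then $s^2-2\equiv V_{\ell+1}\pmod{M^2}$, so $s^2-2$ is admissible by Lemma 5(b).

Suppose it is the trace of a word of even length $n$, with matrix $\gamma=\begin{pmatrix}\lambda&b\\c&\mu\end{pmatrix}$. Modulo $\ell$, the matrix $\gamma\equiv g^n$ is semisimple with determinant $1$ and trace $-2$, so it is $-I$. Thus $v_2(n)=v_2(\ell+1)\ge3$, and so $\gamma\equiv I\pmod8$.

Lemma 7(b) gives $(b/\lambda)=(2/\lambda)=1$. By reciprocity, $(\lambda/b')=1$, where $b'$ is the odd part of $b$.

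On the other hand, dividing (2) by $\ell^2$ gives

$$
-(2p)^2\equiv\bigl((\lambda+1)/\ell\bigr)^2+\frac b\ell\cdot\frac c\ell\pmod\ell.
$$

Since $-1$ is a nonresidue modulo $\ell$, it follows that $\ell$ divides $b$ exactly once. We have $(\lambda/\ell)=-1$, and by (3) every other prime factor of $b'$ contributes $+1$. Hence $(\lambda/b')=-1$, a contradiction. ∎

## 6. The range of the obstruction

Our arguments require the letters to be all even or all congruent modulo $4$. For every other alphabet, no congruence condition determines the symbol.

**Proposition 12.** *Suppose the letters of $A$ are neither all even nor all congruent modulo $4$. For every word over $A$ and every $Q\ge1$, there is a word over $A$ with the same matrix modulo $Q$ and the opposite symbol.*

*Proof.* We may take $A$ to have type $(r,M)$ with $r$ odd and $4\nmid M$, and assume $4M\mid Q$. By Lemma 6, appending a letter $a$ acts on pairs (matrix, symbol) by a permutation $\pi_a$ of $\mathrm{GL}_2(\mathbb Z/Q\mathbb Z)\times\{\pm1\}$. This permutation commutes with changing the sign.

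The permutation $\tau=\pi_{a+1}\pi_a^{-1}$ is independent of $a$. Indeed, it multiplies the matrix on the right by $\begin{pmatrix}1&0\\1&1\end{pmatrix}$. It multiplies the sign by $\sigma(y,z)\sigma(y,z+y)$, where $(z,y)$ is any coprime positive lift of the top row modulo $4$ with $z>ay$.

The finite group generated by the $\pi_a$ with $a\in A$ therefore contains $\tau^M$. So it contains $\pi_a$ for every positive $a\equiv r\pmod M$. Each element of this group is induced by a word over $A$.

Choose words $\mathbf u,\mathbf u'$ of length $12$ whose letters are positive and congruent to $r$ modulo the odd part of $Q$. Modulo the $2$-part of $Q$, let the letters alternate $1,-1$ in $\mathbf u$ and $1,-3$ in $\mathbf u'$. All these letters are congruent to $r$ modulo $M$. Since $(g_1g_{-1})^6=(g_1g_{-3})^6=I$, the two words have the same matrix modulo $Q$.

The symbol of $\mathbf u'$ is $+1$ by Lemma 7(a). For $\mathbf u$, the residues of $q_0,\dots,q_{12}$ modulo $4$ are

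$$1,1,0,1,3,0,3,3,0,3,1,0,1,$$

so its symbol is $-1$ by Lemma 6. Thus the action of $\mathbf u$, followed by the inverse of the action of $\mathbf u'$, sends $(I,1)$ to $(I,-1)$. Some word over $A$ does the same, and prefixing it to the given word proves the claim. ∎
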